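\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Closing Lemma Beyond the $C^1$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $C^{1+\beta}$ diffeomorphisms of a closed manifold, we prove Pugh's closing lemma in the $C^{1+\omega}$ topology for every modulus of continuity with $\omega(r)\log(1/r)\to\infty$. No hyperbolicity and no invariant volume are assumed. The periodic orbit shadows a piece of the given orbit with polynomial accuracy, and for this form of the lemma the condition on $\omega$ is necessary in dimension at least three. As an application, we extend Ma\~n\'e's ergodic closing lemma and the generic density of periodic measures to the same topologies. Smooth counterexamples show that for Dini moduli even coarse shadowing can be impossible.
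\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

One of the oldest questions in dynamics is whether recurrence can be turned into periodicity. Given an orbit that returns close to its starting point, one looks for a small perturbation of the system with a periodic orbit nearby. The answer depends on how smallness is measured. For the $C^r$ topologies with $r>1$, the question is the tenth problem on Smale's list \cite{Smale}; see \cite{AZ} for a survey.

For the $C^1$ topology, the answer is Pugh's closing lemma \cite{Pugh1,Pugh2}. Its proof was extended and simplified by Pugh--Robinson \cite{PR}, Mai \cite{Mai} and Arnaud \cite{Arnaud}, and Ma\~n\'e \cite{Mane} derived from it the ergodic closing lemma. Much of the theory of $C^1$-generic diffeomorphisms rests on these results; see \cite{Crovisier}.

In finer topologies, the known closing lemmas require additional structure. Katok \cite{Katok} treats hyperbolic measures. Asaoka--Irie \cite{AI}, Cristofaro-Gardiner--Prasad--Zhang \cite{CPZ} and Edtmair--Hutchings \cite{EH} treat area-preserving surface maps. Crovisier--Pujals \cite{CP} treat strongly dissipative maps of the disk, and Gan--Shi \cite{GS} treat partially hyperbolic maps with one-dimensional center. On the negative side, there are the examples of Gutierrez \cite{Gutierrez} on the punctured torus and of Herman \cite{Herman} for Hamiltonian flows. To our knowledge, no closing lemma for arbitrary diffeomorphisms in dimension at least two has been proved in any explicit topology finer than $C^1$.

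The obstacle is one of scaling. The $C^1$ size of a local perturbation does not change when its support is shrunk, whereas every stronger norm blows up; see \cite[Section~1.3.1]{BCW}. Pugh spreads the perturbation over $N$ iterates and then lets its scale tend to zero with $N$ fixed. In a finer topology, $N$ has to grow as the scale decreases.

The topologies immediately above $C^1$ are given by a modulus of continuity $\omega$ for the derivative. The recent paper \cite{Dini} extends the Ledrappier--Young characterization of SRB measures, under domination, to Dini moduli. Its key idea is that the nonlinearity met along an orbit is the sum of the values of $\omega$ at the exponentially small sizes of the plaques, and that nonuniform constants are harmless when they only rescale the argument of $\omega$. We read this sum as a budget for perturbations. At scale $s$, the dynamics stays almost linear for about $\log(1/s)$ iterates, so the available budget is of order
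\[
    \omega(s)\log(1/s).
\]

We prove that orbits can be closed as soon as this quantity tends to infinity. We then use the distortion argument of \cite{Dini} to show that the condition cannot be weakened if the periodic orbit is to follow the original one.

\subsection{The main theorem}

Let $M$ be a closed connected manifold of dimension $d$. The norm $\|\cdot\|_\omega$ that defines the $C^{1+\omega}$ topology is recalled in Section~\ref{sec:moduli}. We call a modulus of continuity $\omega$ \emph{slow} if
\[
    \lim_{r\to0}\omega(r)\log(1/r)=\infty .
\]
For instance, $(\log(1/r))^{-\gamma}$ is slow for $0<\gamma<1$, and it is Dini for $\gamma>1$.

An \emph{orbit segment} of $f$ is a sequence $(x_0,\dots,x_n)$ with $n\ge1$ and $x_{i+1}=f(x_i)$.

\begin{definition}\label{def:closes}
A diffeomorphism $g$ \emph{$\delta$-closes} the orbit segment $(x_0,\dots,x_n)$ if there are $0\le a<b\le n$ and a point $p$ such that $g^{b-a}(p)=p$, the points $x_a$ and $x_b$ lie within $\delta$ of $x_0$, and
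\[
    \dist(g^jp,x_{a+j})\le\delta,\qquad 0\le j\le b-a .
\]
\end{definition}

As in Pugh's argument, one is allowed to pass to a subsegment.

\begin{maintheorem}\label{main}
Let $f\in\Diff^{1+\beta}(M)$ with $0<\beta\le1$, let $\omega$ be a slow modulus, and let $\varepsilon>0$. If $r>0$ is small enough, then every orbit segment with $\dist(x_0,x_n)\le r$ is $r^{1/3}$-closed by a diffeomorphism $g=h\circ f$, with $h\in\Diff^\infty(M)$, such that
\[
    \|g-f\|_\omega\le\varepsilon,
    \qquad
    \|g-f\|_{C^1}\le\frac{C_f}{\log(1/r)} .
\]
Conversely, if $d\ge3$ and $\omega$ is not slow, then this statement fails for some $f\in\Diff^\infty(M)$ and some $\varepsilon>0$.
\end{maintheorem}

The main difficulty is to spend the budget without loss. We need a version of Pugh's algebraic lemma in which $N$ iterates reduce the $C^1$ size of the perturbation to $O(1/N)$, for every sequence of linear maps and in every dimension. We obtain it by minimizing a function on the space of Euclidean norms. The minimizer is a matrix version of Tyler's scatter estimator \cite{Tyler}, also known as the Forster transform \cite{Forster}. Its eccentricity is exponential in $N$, but this loss appears only inside the argument of $\omega$, where it does no harm.

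To carry this out, we first select the scale of the return, so that the later choices cannot lead to a much smaller one. Near-periodic orbits of period at most $N$ are then closed by a single perturbation. In the remaining case the tube of length $N$ is embedded, and we apply Pugh's selection argument in the new norm.

\subsection{Nonwandering points}

The classical form of the closing lemma follows at once.

\begin{corollary}\label{cor:closing}
Let $f\in\Diff^{1+\beta}(M)$, let $\omega$ be slow, and let $x$ be a nonwandering point of $f$. Then $x$ is periodic for diffeomorphisms arbitrarily close to $f$ in the $C^{1+\omega}$ topology.
\end{corollary}

The corollary applies to the $C^{1+(\log)^{-\gamma}}$ topologies with $\gamma<1$. It does not reach $C^{1+\alpha}$, so it is not a solution of Smale's problem as he posed it.

\subsection{Ergodic measures}

Let $\mathcal D_\omega$ be the closure of $\Diff^\infty(M)$ in $\Diff^{1+\omega}(M)$. It is a Baire space. A \emph{periodic measure} is the invariant probability measure on a periodic orbit. In the $C^1$ topology, the next result is due to Ma\~n\'e \cite{Mane}; see also \cite{ABC}.

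\begin{theorem}\label{thm:ergodic}
Let $\omega$ be slow.
\begin{enumerate}
\item If $f\in\Diff^{1+\beta}(M)$, then every ergodic measure of $f$ is a weak-$*$ limit of periodic measures of diffeomorphisms $g_k$ with $\|g_k-f\|_\omega\to0$.
\item For $f$ in a residual subset of $\mathcal D_\omega$, every ergodic measure of $f$ is a weak-$*$ limit of measures on hyperbolic periodic orbits of $f$.
\end{enumerate}
\end{theorem}

\subsection{Optimality}

Let $\omega_{D\varphi}$ denote the modulus of continuity of the derivative of a map $\varphi$. The converse part of the Main Theorem comes from the following estimate.

\begin{theorem}\label{thm:example}
Let $d\ge3$. There are $f\in\Diff^\infty(M)$ and $c>0$ with the following property. For every $0<r\le c$ there is an orbit segment with $\dist(x_0,x_n)\le r$ such that, whenever $0<\delta\le c$ and $g\in\Diff^1(M)$ $\delta$-closes this segment,
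\begin{equation}\label{eq:lower}
    \|g-f\|_{C^1}+\sum_{0\le i\le\log(1/r)}\omega_{D(g-f)}(2^{-i}\delta)\ge c .
\end{equation}
\end{theorem}

In particular, the rate $1/\log(1/r)$ in the Main Theorem is optimal. Moreover, if $\omega$ is Dini, then no $C^{1+\omega}$-small perturbation closes these segments, even with the fixed accuracy $\delta=c$. Both conclusions concern closing in the sense of Definition~\ref{def:closes}. We do not claim that Corollary~\ref{cor:closing} fails for Dini moduli.

Here is the plan. Section~\ref{sec:moduli} fixes the norms and estimates elementary perturbations. Section~\ref{sec:geometric} constructs the adapted norm and closes orbits at a given scale. Section~\ref{sec:proof} proves the direct part of Main Theorem~\ref{main} and Corollary~\ref{cor:closing}. Section~\ref{sec:ergodic} proves Theorem~\ref{thm:ergodic}. Section~\ref{sec:example} contains the counterexamples.

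\section{Moduli of continuity}\label{sec:moduli}

\subsection{Definition of the topologies}

\begin{definition}
A \emph{modulus of continuity} is a continuous, concave, non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$ that vanishes only at $0$. It is \emph{Dini} if $\sum_{i\ge0}\omega(2^{-i})<\infty$.
\end{definition}

By concavity, for $r\ge0$, $\lambda\ge1$ and $R>0$,
\begin{equation}\label{eq:concave}
    \omega(\lambda r)\le\lambda\,\omega(r),
    \qquad
    \min\{1,r/R\}\le\omega(r)/\omega(R).
\end{equation}

Embed $M$ in a Euclidean space $\mathbb E$, and give it the induced Riemannian metric. For $\varphi\in C^1(M,\mathbb E)$, regard $D\varphi(x)$ as an endomorphism of $\mathbb E$ that vanishes on $(T_xM)^\perp$. Put
\[
    \omega_{D\varphi}(r)=\sup_{\dist(x,y)\le r}\|D\varphi(x)-D\varphi(y)\|,
    \qquad
    \|\varphi\|_\omega=\|\varphi\|_{C^1}+\sup_{r>0}\frac{\omega_{D\varphi}(r)}{\omega(r)} .
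\]
The function $\omega_{D\varphi}$ is subadditive. The space $\Diff^{1+\omega}(M)$ consists of the $C^1$ diffeomorphisms with $\|f\|_\omega<\infty$, and it carries the distance $\|f-g\|_\omega$. The case $\omega(r)=r^\beta$ defines $\Diff^{1+\beta}(M)$. If $\omega$ is slow, then $r^\beta/\omega(r)\to0$ as $r\to0$, and so $\Diff^{1+\beta}(M)\subset\Diff^{1+\omega}(M)$.

\subsection{Elementary perturbations}

An \emph{$(\varepsilon,R)$-perturbation} is a map $h\in\Diff^\infty(M)$ with
\[
    \|h-\id\|_{C^1}\le\varepsilon,
    \qquad
    \omega_{D(h-\id)}(r)\le\varepsilon r/R\quad\text{for all }r\ge0 .
\]

\begin{lemma}\label{lem:bump}
There is $C_0\ge2$, depending only on $M$, with the following property. Let $B(y_j,R_j)$ be finitely many disjoint open balls with $R\le R_j\le1/C_0$. Let $\dist(y_j',y_j)\le\varepsilon R_j$, where $\varepsilon\le1/C_0$. Then there is a $(C_0\varepsilon,R)$-perturbation, supported in the union of the balls, that sends each $y_j'$ to $y_j$.
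\end{lemma}

\begin{proof}
Fix a smooth radial function $\chi$, supported in the open unit ball and equal to $1$ on the ball of radius $1/2$. In the exponential chart at $y_j$, where $y_j'$ has coordinate $u'$, use the map $u\mapsto u-\chi(u/R_j)u'$. Its difference from the identity has first derivative $O(\varepsilon)$ and second derivative $O(\varepsilon/R_j)$.
\end{proof}

\begin{lemma}\label{lem:cost}
Let $f\in\Diff^{1+\omega}(M)$, and let $h$ be an $(\varepsilon,R)$-perturbation with $R\le1$. Then
\[
    \|h\circ f-f\|_{C^1}\le C_f\,\varepsilon,
    \qquad
    \|h\circ f-f\|_\omega\le C_{f,\omega}\,\varepsilon/\omega(R).
\]
\end{lemma}

\begin{proof}
Let $\varphi=h-\id$, so that $h\circ f-f=\varphi\circ f$. The first bound is clear. By \eqref{eq:concave},
\[
    \omega_{D\varphi}(r)\le2\varepsilon\min\{1,r/R\}\le2\varepsilon\,\omega(r)/\omega(R).
\]
If $L\ge1$ bounds $\|Df\|$, then $\omega_{D(\varphi\circ f)}(r)\le L\,\omega_{D\varphi}(Lr)+\varepsilon\,\omega_{Df}(r)$. The second bound now follows from \eqref{eq:concave}.
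\end{proof}

\section{Geometry of a return}\label{sec:geometric}

The constructions of this section drive both closing theorems. We begin with two statements in Euclidean geometry and then transfer them to the dynamics.

\subsection{A balanced norm}

\begin{proposition}\label{prop:balanced}
Let $V$ be a Euclidean space of dimension $d$, with norm $|\cdot|$. Let $A_1,\dots,A_N$ be linear isomorphisms from $V$ to Euclidean spaces, with $\|A_j^{\pm1}\|\le H$, and put $\Theta=(dH^4)^d$. There are a Euclidean norm $\|\cdot\|_*$ on $V$ and numbers $\varrho_1,\dots,\varrho_N>0$ such that, for all $v\in V$ and $1\le j\le N$:
\begin{enumerate}
\item[(B1)] $\varrho_j\|v\|_*\le|A_jv|$;
\item[(B2)] there are $0=w_0,w_1,\dots,w_N=v$ with
\[
    \Bigl\|w_j-\frac v2\Bigr\|_*\le\frac{\|v\|_*}2,
    \qquad
    |A_j(w_j-w_{j-1})|\le\frac dN\,\varrho_j\|v\|_*;
\]
\item[(B3)] $\Theta^{-1}|v|\le\|v\|_*\le\Theta|v|$ and $\Theta^{-1}\le\varrho_j\le\Theta$.
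\end{enumerate}
\end{proposition}

\begin{proof}
Put $S_j=(A_j^{*}A_j)^{-1}$, so that $H^{-2}I\le S_j\le H^2I$. On the positive definite symmetric operators with $\det P=1$, consider
\[
    \Phi(P)=\sum_{j=1}^N\log\tr(PS_j).
\]
We have $\Phi(P)\ge N\log(H^{-2}\|P\|)$ and $\Phi(I)\le N\log(dH^2)$. Hence $\Phi$ attains its minimum at some $P$, and
\[
    1\le\|P\|\le dH^4,\qquad\|P^{-1}\|\le(dH^4)^{d-1}.
\]
Define
\[
    \|v\|_*=|P^{1/2}v|,\qquad
    \varrho_j=\tr(PS_j)^{-1/2},\qquad
    T_j=\varrho_j^2\,P^{1/2}S_jP^{1/2}.
\]
The bounds on $P$ give (B3).

Each $T_j$ is positive definite with trace $1$, so $T_j\le I$. For a symmetric operator $X$ of trace zero, the derivative of $\Phi(P^{1/2}e^{\tau X}P^{1/2})$ at $\tau=0$ is $\sum_j\tr(XT_j)$, and it vanishes. Thus $\sum_jT_j$ is scalar, and comparing traces gives
\begin{equation}\label{eq:balance}
    \sum_{j=1}^NT_j=\frac Nd\,I .
\end{equation}

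Write $\hat v=P^{1/2}v$. Then
\begin{equation}\label{eq:Aj}
    |A_jv|^2=\varrho_j^2\,\langle T_j^{-1}\hat v,\hat v\rangle ,
\end{equation}
which proves (B1). For (B2), define $w_j$ by $\hat w_j=\frac dN(T_1+\dots+T_j)\hat v$. By \eqref{eq:balance}, $w_N=v$, and the symmetric operator $\frac dN(T_1+\dots+T_j)$ lies between $0$ and $I$. Its distance from $I/2$ is therefore at most $1/2$, which is the first inequality. By \eqref{eq:Aj},
\[
    |A_j(w_j-w_{j-1})|^2=\varrho_j^2\,\frac{d^2}{N^2}\,\langle T_j\hat v,\hat v\rangle
    \le\varrho_j^2\,\frac{d^2}{N^2}\,\|v\|_*^2 .\qedhere
\]
\end{proof}

\subsection{Selection of a pair}

The next lemma is Pugh's selection argument, with a record of the scale at which it stops.

\begin{lemma}\label{lem:selection}
Let $(u_i)_{i\in I}$ be points of a Euclidean space, indexed by a finite set $I\subset\mathbb Z$. Let $a<b$ belong to $I$, and let $t_0>0$ satisfy $\|u_a-u_b\|\le t_0$. Then there are $a\le a'<b'\le b$ in $I$ and $t=(4/5)^kt_0$, with $k\ge0$ an integer, such that:
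\begin{enumerate}
\item $\|u_{a'}-u_{b'}\|\le t$, and both points lie within $5t_0$ of $u_a$;
\item no $u_i$ with $a'<i<b'$ lies within $3t/5$ of $(u_{a'}+u_{b'})/2$;
\item $k$ is at most the number of $i\in I$ with $a<i<b$ and $\|u_i-u_a\|\le5t_0$;
\item if $k\ge1$, then $(a',b')\ne(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $(a',b')=(a,b)$ and $t=t_0$. Suppose that (2) fails for an index $i$. The parallelogram law gives
\[
    \|u_i-u_{a'}\|^2+\|u_i-u_{b'}\|^2\le2(3t/5)^2+t^2/2\le2(4t/5)^2 .
\]
So $u_i$ is within $4t/5$ of one of the two points. Keep that point, replace the other by $u_i$, and replace $t$ by $4t/5$. Each step uses a new index, so the process stops. All points used lie within $\sum_{k\ge0}(4/5)^kt_0=5t_0$ of $u_a$.
\end{proof}

\subsection{Regular scales}

For the rest of this section, fix $f\in\Diff^1(M)$, $0<\beta\le1$, and a bound $L\ge2$ for $\|Df^{\pm1}\|$. We call $s>0$ a \emph{regular scale} if
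\[
    \omega_{Df}(s^{1/2})<s^{\beta/4}.
\]
If $f\in\Diff^{1+\beta}(M)$, then all small scales are regular. Below, $s$ is a regular scale that is small in terms of $M$, $L$ and $\beta$. Put
\[
    N=\Bigl\lfloor\frac{\beta\log(1/s)}{400\,d\log L}\Bigr\rfloor,
    \qquad
    \Theta=(dL^{4N})^d .
\]
Then
\begin{equation}\label{eq:Theta}
    L^N\le\Theta\le s^{-\beta/50}\le s^{-1/50}.
\end{equation}
For $z\in M$, let $\|\cdot\|_z$ be the norm on $T_zM$ that Proposition~\ref{prop:balanced} associates with $A_j=Df^j(z)$, $1\le j\le N$, and $H=L^N$.

\begin{lemma}\label{lem:linear}
For $z\in M$, $1\le j\le N$, and $u,u'\in T_zM$ with $|u|,|u'|\le s^{3/4}$,
\[
    \tfrac12|A_j(u-u')|\le\dist\bigl(f^j(\exp_zu),f^j(\exp_zu')\bigr)\le2|A_j(u-u')| .
\]
\end{lemma}

\begin{proof}
For $i\le N$, the set $f^i(B(z,s^{3/4}))$ lies within $s^{1/2}$ of $f^iz$. Read in exponential charts along the orbit of $z$, the derivative of $f$ on this set differs from $Df(f^iz)$ by at most $\eta=Cs^{\beta/4}$. Hence $F_j=\exp_{f^jz}^{-1}\circ f^j\circ\exp_z$ satisfies $\|DF_j-A_j\|\le N(L+\eta)^{N-1}\eta\le NL^N\eta$. It follows that
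\[
    |F_j(u)-F_j(u')-A_j(u-u')|\le NL^{2N}\eta\,|A_j(u-u')| .
\]
By \eqref{eq:Theta}, $NL^{2N}\eta\to0$ as $s\to0$. The charts are almost isometric at this scale, and the lemma follows.
\end{proof}

\begin{definition}
An orbit segment $(x_a,\dots,x_b)$ \emph{closes at scale $s$} if there are a $(40dC_0/N,s^2)$-perturbation $h$ and a point $p$ such that $g=h\circ f$ satisfies $g^{b-a}(p)=p$ and $\dist(g^jp,x_{a+j})\le s^{1/2}$ for $0\le j\le b-a$.
\end{definition}

If $f\in\Diff^{1+\omega}(M)$, then Lemma~\ref{lem:cost} gives, for such a map $g$,
\begin{equation}\label{eq:budget}
    \|g-f\|_{C^1}\le\frac{C}{\log(1/s)},
    \qquad
    \|g-f\|_\omega\le\frac{C}{\omega(s^2)\log(1/s^2)} .
\end{equation}
The last quantity tends to zero with $s$ exactly when $\omega$ is slow.

\subsection{Short returns}

\begin{lemma}\label{lem:short}
Let $(x_a,\dots,x_b)$ be an orbit segment with $b-a\le N$ and $\dist(x_a,x_b)\le s^{2/3}$. Then some subsegment $(x_{a'},\dots,x_{b'})$ closes at scale $s$ and satisfies
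\[
    \dist(x_{a'},x_a)\le s^{3/5},\qquad\dist(x_{a'},x_{b'})\le s^{3/5}.
\]
\end{lemma}

\begin{proof}
Put $r_k=(N+1)^ks^{2/3}$. Suppose that $(a',b')$ satisfies $b'-a'\le2^{-k}N$ and $\dist(x_{a'},x_{b'})\le r_k$, as $(a,b)$ does for $k=0$. If some $x_i$ with $a'<i<b'$ belongs to $B(x_{a'},Nr_k)$, then it is within $r_{k+1}$ of both endpoints. The shorter of $(a',i)$ and $(i,b')$ then satisfies the same conditions for $k+1$.

The process stops at some $k\le\log_2N$. Since $N=O(\log(1/s))$, we have $r_0+\dots+r_{k+1}\le s^{3/5}$, which gives both distance bounds. By Lemma~\ref{lem:bump}, there is a $(C_0/N,s^2)$-perturbation $h$, supported in $B(x_{a'},Nr_k)$, with $h(x_{b'})=x_{a'}$. It fixes the intermediate points. So $x_{a'},\dots,x_{b'-1}$ is a periodic orbit of $h\circ f$.
\end{proof}

\subsection{Closing along a tube}

We call a point $z$ \emph{$s$-aperiodic} if $\dist(z,f^qz)>s^{2/3}$ for $1\le q\le N$. In this case the sets
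\begin{equation}\label{eq:tube}
    f^j\bigl(B(z,s^{3/4})\bigr),\qquad0\le j\le N,
\end{equation}
are pairwise disjoint. Indeed, if $y$ and $f^qy$ both belong to $B(z,s^{3/4})$, with $1\le q\le N$, then $\dist(z,f^qz)\le(1+L^N)s^{3/4}\le s^{2/3}$.

\begin{proposition}\label{prop:tube}
Let $z$ be $s$-aperiodic, and let $(x_a,\dots,x_b)$ be an orbit segment with $x_a=\exp_zu$ and $x_b=\exp_zu'$. Assume that
\[
    |u|,|u'|\le s^{4/5},\qquad\|u-u'\|_z\le t,\qquad s^{3/2}\le t\le s^{9/10}.
\]
Assume also that no $x_i$ with $a<i<b$ belongs to
\[
    \mathcal B=\exp_z\Bigl\{w:\Bigl\|w-\frac{u+u'}2\Bigr\|_z\le\frac{3t}5\Bigr\}.
\]
Then the segment closes at scale $s$.
\end{proposition}

\begin{proof}
By (B3) and \eqref{eq:Theta}, $\mathcal B\subset B(z,2s^{4/5})$. So the sets $f^j(\mathcal B)$, $0\le j\le N$, are pairwise disjoint by \eqref{eq:tube}. Since $x_a,x_b\in\mathcal B$, it follows that $b-a>N$.

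Let $w_0,\dots,w_N$ be given by (B2) for $v=u-u'$, and put
\[
    y_j=f^j\bigl(\exp_z(u'+w_j)\bigr),\qquad R_j=\varrho_jt/20 .
\]
Then $y_0=x_b$ and $y_N=x_{a+N}$. By (B3) and \eqref{eq:Theta}, $s^2\le R_j\le s^{0.88}$. By Lemma~\ref{lem:linear} and (B2),
\begin{equation}\label{eq:step}
    \dist(fy_{j-1},y_j)\le\frac{2d}N\,\varrho_jt=\frac{40d}N\,R_j,\qquad1\le j\le N .
\end{equation}

We claim that $B(y_j,R_j)\subset f^j(\mathcal B)$. Let $y\in B(y_j,R_j)$. The point $f^{-j}y$ is within $L^NR_j\le s^{0.86}$ of $\exp_z(u'+w_j)$, so it equals $\exp_zw$ with $|w|\le s^{3/4}$. By (B1) and Lemma~\ref{lem:linear},
\[
    \varrho_j\|w-u'-w_j\|_z\le|A_j(w-u'-w_j)|\le2R_j=\varrho_jt/10 .
\]
By (B2), the point $u'+w_j$ is within $t/2$ of $(u+u')/2$ for $\|\cdot\|_z$. Hence $\exp_zw\in\mathcal B$, as claimed.

In particular, the balls $B(y_j,R_j)$ are disjoint. By \eqref{eq:step} and Lemma~\ref{lem:bump}, there is a $(40dC_0/N,s^2)$-perturbation $h$, supported in their union, such that $g=h\circ f$ sends $y_{j-1}$ to $y_j$ for $1\le j\le N$.

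Let $a+N<i\le b$. If $x_i$ belonged to $f^j(\mathcal B)$ with $1\le j\le N$, then we would have $x_{i-j}\in\mathcal B$ and $a<i-j<b$, which is excluded. So $h$ fixes $x_i$. The $g$-orbit of $p=x_b$ is therefore
\[
    x_b=y_0,\ y_1,\ \dots,\ y_N=x_{a+N},\ x_{a+N+1},\ \dots,\ x_b .
\]
For $j\le N$, both $y_j$ and $x_{a+j}$ belong to $f^j(\mathcal B)$, whose diameter is at most $4L^Ns^{4/5}\le s^{1/2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We prove the direct statement here. The converse is proved in Section~\ref{sec:example}. The norm $\|\cdot\|_z$ depends on the scale, so the scale has to be fixed before Lemma~\ref{lem:selection} is applied.

\begin{lemma}\label{lem:scale}
Let $(x_0,\dots,x_n)$ be an orbit segment with $\dist(x_0,x_n)\le r$. There are $0<s\le r$ and $0\le a<b\le n$ such that
\[
    \dist(x_a,x_0)\le4r^{1/2},\qquad\dist(x_a,x_b)\le s,
\]
and such that every pair $(a',b')\ne(a,b)$ with $a\le a'<b'\le b$ and $\dist(x_{a'},x_a)\le s^{1/2}$ satisfies $\dist(x_{a'},x_{b'})>s/2$.
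\end{lemma}

\begin{proof}
Start with $(a,b)=(0,n)$ and $s=r$. If the last property fails for $(a',b')$, replace $(a,b)$ by $(a',b')$ and $s$ by $s/2$. The interval becomes shorter, so the process stops. The first endpoint moves in total by at most $\sum_{k\ge0}(2^{-k}r)^{1/2}\le4r^{1/2}$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main}, direct part]
Take $r$ so small that every $s\le r$ is a small regular scale. Let $s,a,b$ be given by Lemma~\ref{lem:scale}, and put $z=x_a$. We claim that some subsegment of $(x_a,\dots,x_b)$, with both ends in $B(z,s^{1/2})$, closes at scale $s$.

\smallskip
\noindent{\bf Case 1.} {\it Either $b-a\le N$, or $z$ is not $s$-aperiodic.} If $b-a\le N$, apply Lemma~\ref{lem:short} to $(x_a,\dots,x_b)$. Otherwise there is $q\le N<b-a$ with $\dist(x_a,x_{a+q})\le s^{2/3}$, and we apply it to $(x_a,\dots,x_{a+q})$.

\smallskip
\noindent{\bf Case 2.} {\it We have $b-a>N$, and $z$ is $s$-aperiodic.} Let $I$ be the set of $i\in[a,b]$ with $x_i\in B(z,s^{3/4})$, and put $u_i=\exp_z^{-1}x_i$. Then $u_a=0$ and $\|u_b\|_z\le\Theta s$. Apply Lemma~\ref{lem:selection} with the norm $\|\cdot\|_z$ and $t_0=\Theta s$, and let $a',b',t,k$ be the result. By \eqref{eq:Theta},
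\[
    |u_{a'}|,|u_{b'}|\le5\Theta^2s\le s^{4/5},\qquad t\le s^{9/10}.
\]
If $k=0$, then $t\ge s$. If $k\ge1$, then Lemma~\ref{lem:scale} gives $\dist(x_{a'},x_{b'})>s/2$, so that
\[
    t\ge\|u_{a'}-u_{b'}\|_z\ge s/(4\Theta)\ge s^{3/2}.
\]
The set $\mathcal B$ associated with $u_{a'}$, $u_{b'}$ and $t$ lies in $B(z,s^{3/4})$. By item (2) of Lemma~\ref{lem:selection}, it contains no $x_i$ with $a'<i<b'$. Proposition~\ref{prop:tube} now proves the claim.

\smallskip
The ends of the subsegment are within $5r^{1/2}\le r^{1/3}$ of $x_0$, and the shadowing error is at most $s^{1/2}\le r^{1/3}$. Since $s\le r$ and $\omega$ is slow, \eqref{eq:budget} gives both bounds on $g-f$ when $r$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closing}]
For every $r>0$ there is an orbit segment with both ends in $B(x,r/2)$. The preceding proof gives maps $g_r=h_r\circ f$ with periodic points $p_r\to x$ as $r\to0$. Here $h_r$ is an $(\varepsilon_r,R_r)$-perturbation with $\varepsilon_r/\omega(R_r)\to0$. Choose smooth diffeomorphisms $\Psi_r$, tending to the identity in the $C^\infty$ topology, with $\Psi_r(p_r)=x$. Then $x$ is periodic for
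\[
    \Psi_r\circ g_r\circ\Psi_r^{-1}=\tilde h_r\circ f_r,
    \qquad
    \tilde h_r=\Psi_rh_r\Psi_r^{-1},\quad f_r=\Psi_rf\Psi_r^{-1}.
\]
The maps $f_r$ are bounded in $C^{1+\beta}$ and tend to $f$ in $C^1$. Since $\tau^\beta/\omega(\tau)\to0$ as $\tau\to0$, it follows that $\|f_r-f\|_\omega\to0$. Finally, $\tilde h_r$ is a $(C\varepsilon_r,R_r)$-perturbation, so Lemma~\ref{lem:cost} gives $\|\tilde h_r\circ f_r-f_r\|_\omega\to0$.
\end{proof}

\section{Application: periodic approximation of measures}\label{sec:ergodic}

We now prove Theorem~\ref{thm:ergodic}. The counting argument goes back to Ma\~n\'e \cite{Mane}. Here it also bounds the number of steps in Lemma~\ref{lem:selection}, so that we can work at a prescribed scale. This is what allows us to treat generic elements of $\mathcal D_\omega$, whose derivatives need not be H\"older.

\begin{proposition}\label{prop:ergodic}
Let $\omega$ be slow, and let $f\in\Diff^{1+\omega}(M)$ have arbitrarily small regular scales for some $\beta$. Then every ergodic measure $\mu$ of $f$ is a weak-$*$ limit of periodic measures of maps $h_k\circ f$, with $h_k$ smooth and $\|h_k\circ f-f\|_\omega\to0$.
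\end{proposition}

\begin{proof}
We may assume that $\mu$ is not periodic, so that $\mu$-almost no point is periodic. Let $W_1$ be the Wasserstein distance, and write $\mu_{y,n}=\frac1n\sum_{i<n}\delta_{f^iy}$. Fix a small $\varepsilon\in(0,1/2)$. By Birkhoff's theorem, there are $n_0$, $\delta>0$ and a Borel set $G$ with $\mu(G)>1-\varepsilon$ such that every $y\in G$ satisfies
\[
    W_1(\mu_{y,n},\mu)\le\varepsilon\ \text{ for }n\ge n_0,
    \qquad
    \dist(y,f^qy)>\delta\ \text{ for }1\le q<n_0 .
\]
By \eqref{eq:budget}, it suffices to find, for each small regular $s$, a segment $(x_a,\dots,x_b)$ that closes at scale $s$ and satisfies $W_1(\mu_{x_a,b-a},\mu)\le2\varepsilon$.

\smallskip
\noindent{\bf Case 1.} {\it Some $y\in G$ is not $s$-aperiodic.} Write $x_i=f^iy$. Lemma~\ref{lem:short} gives $0\le a<b\le N$ such that $(x_a,\dots,x_b)$ closes at scale $s$ and $\dist(x_a,x_b)\le s^{3/5}$. Put $n=b-a$. For $0\le i\le a$,
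\[
    \dist(x_i,x_{i+n})\le L^Ns^{3/5}\le s^{1/2}.
\]
Taking $i=0$ shows that $n\ge n_0$. The same inequality gives $W_1(\mu_{x_a,n},\mu_{y,n})\le Ns^{1/2}\le\varepsilon$.

\smallskip
\noindent{\bf Case 2.} {\it Every point of $G$ is $s$-aperiodic.} Choose a maximal $s^{5/6}$-separated subset of $G$. For each of its points $z$, choose a maximal subset of $\{u\in T_zM:|u|\le s^{5/6}\}$ that is $s/2$-separated for $\|\cdot\|_z$. To each pair $(z,u)$ so obtained, associate
\[
    D=\exp_z\{w:\|w-u\|_z\le s/2\},
    \qquad
    D^+=\exp_z\{w:\|w-u\|_z\le6s\}.
\]
The sets $D$ cover $G$, and $D^+\subset B(z,2s^{5/6})$. A given point is within $2s^{5/6}$ of a bounded number of the points $z$. For each $z$, it belongs to at most $25^d$ of the sets $D^+$. So the sets $D^+$ have multiplicity at most a constant $m_0$ that depends only on $M$. We take $\varepsilon<1/(4m_0)$.

Let $\phi$ equal $1$ on $G$ and $1/\varepsilon$ elsewhere. Then $\sum\int_{D^+}\phi\,d\mu\le2m_0$, while $\sum\mu(D)\ge1/2$. Hence some pair $(z,u)$ satisfies
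\[
    \mu(D)>0,\qquad\int_{D^+}\phi\,d\mu\le4m_0\,\mu(D).
\]
By Kac's formula, there is $x_0\in D$ whose first return time $n$ to $D$ satisfies
\[
    \sum_{0\le i<n}(\phi\,\mathbf 1_{D^+})(x_i)\le4m_0,
    \qquad x_i=f^ix_0 .
\]
Thus at most $4m_0$ of the points $x_0,\dots,x_{n-1}$ belong to $D^+$, and all those that do belong to $G$.

Apply Lemma~\ref{lem:selection} to the visits of $(x_0,\dots,x_n)$ to $B(z,s^{3/4})$, with the norm $\|\cdot\|_z$ and $t_0=s$. The ball of radius $5s$ about $\exp_z^{-1}x_0$ is contained in $\exp_z^{-1}D^+$. We obtain $0\le a<b\le n$ with $x_a,x_b\in D^+$, and
\[
    s\ge t\ge(4/5)^{4m_0}s\ge s^{3/2}.
\]
By Proposition~\ref{prop:tube}, $(x_a,\dots,x_b)$ closes at scale $s$. Since $x_a\in G$ and $\dist(x_a,x_b)\le\delta$, we have $b-a\ge n_0$. Hence $W_1(\mu_{x_a,b-a},\mu)\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
Item (1) is a special case of Proposition~\ref{prop:ergodic}.

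For item (2), take $\beta=1$. Let $\mathcal O_k$ be the set of $f\in\mathcal D_\omega$ that have a regular scale smaller than $1/k$. It is open and contains $\Diff^\infty(M)$, so it is dense. Let $(\mathcal V_j)$ be a countable base for the weak-$*$ topology. Let $\mathcal H_j$ be the open set of $f\in\mathcal D_\omega$ that have a hyperbolic periodic orbit whose measure belongs to $\mathcal V_j$. The set
\[
    \mathcal R=\bigcap_k\mathcal O_k\cap\bigcap_j(\mathcal D_\omega\setminus\partial\mathcal H_j)
\]
is residual.

Let $f\in\mathcal R$, and let $\mu\in\mathcal V_j$ be ergodic for $f$. Left composition with a smooth diffeomorphism preserves $\mathcal D_\omega$. So, by Proposition~\ref{prop:ergodic}, $f$ is a limit of maps in $\mathcal D_\omega$ that have a periodic measure in $\mathcal V_j$. The corresponding orbit can be made hyperbolic by a further composition with a diffeomorphism that is $C^\infty$-close to the identity and fixes the orbit pointwise. Hence $f\in\overline{\mathcal H_j}$. Since $f\notin\partial\mathcal H_j$, we conclude that $f\in\mathcal H_j$.
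\end{proof}

\section{Dini counterexamples}\label{sec:example}

This section proves Theorem~\ref{thm:example} and does not use Sections~\ref{sec:geometric}--\ref{sec:ergodic}. We construct an orbit segment that cannot be closed without changing a ratio of distances between three nearby pieces of orbit. We then show that a perturbation changes such a ratio by at most the sum in \eqref{eq:lower}.

\subsection{The model}

Write points of $\R^d$ as $(u,v,\theta)\in\R\times\R^{d-2}\times\R$, and use the maximum norm. Let $e$ be the first basis vector of $\R^{d-2}$. Take four symbols $\mathsf c_0,\mathsf c_1,\mathsf e_0,\mathsf e_1$. Assign to them the four numbers $\kappa_\sigma\in\{\pm0.02,\pm0.06\}$ and the maps
\[
    \varphi_{\mathsf c_i}(\theta)=(\theta+2i)/3,
    \qquad
    \varphi_{\mathsf e_i}(\theta)=3\theta-2i .
\]
On the box $R_\sigma=\{|u-\kappa_\sigma|\le1/200,\ |v|\le1/10,\ -1\le\theta\le2\}$, set
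\[
    f(u,v,\theta)=\Bigl(20(u-\kappa_\sigma),\ \frac v{20}+\kappa_\sigma e,\ \varphi_\sigma(\theta)\Bigr).
\]
The boxes are disjoint, their images are disjoint, and the four affine maps preserve orientation. By the disk theorem \cite[Section~8.3]{Hirsch}, $f$ extends to a compactly supported smooth diffeomorphism of $\R^d$. Using a chart, we regard it as an element of $\Diff^\infty(M)$.

Let $(\sigma_j)_{j\in\mathbb Z}$ be a sequence of symbols, and let $\theta_j\in[0,1]$ satisfy $\theta_{j+1}=\varphi_{\sigma_j}(\theta_j)$. Put
\begin{equation}\label{eq:coding}
    u_j=\sum_{i\ge0}20^{-i}\kappa_{\sigma_{j+i}},
    \qquad
    v_j=\sum_{i\ge0}20^{-i}\kappa_{\sigma_{j-1-i}}\,e .
\end{equation}
Then $(u_j,v_j,\theta_j)$ is an orbit of $f$. Its $j$-th point lies in $R_{\sigma_j}$, at distance at least $10^{-3}$ from the boundary, and $|u_j|,|v_j|\le0.07$.

For an integer $m=\sum_{i\ge1}m_i2^{i-1}$ with digits $m_i\in\{0,1\}$, put $V(m)=\sum_i2m_i3^{-i}$. If $2^\nu$ is the largest power of $2$ that divides $m-m'\ne0$, then
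\begin{equation}\label{eq:V}
    3^{-\nu-1}\le|V(m)-V(m')|\le3^{-\nu},
\end{equation}
and the sign of $V(m)-V(m')$ is that of $m_{\nu+1}-m'_{\nu+1}$.

Fix a large integer $\ell$. For $0\le m\le2^{\ell-1}$, consider the word
\[
    W_m=\mathsf c_{m_\ell}\cdots\mathsf c_{m_1}\mid\mathsf e_{m_1}\cdots\mathsf e_{m_\ell},
\]
where the bar marks its \emph{middle}. If $\theta=0$ at the beginning of $W_m$, then for $0\le j\le\ell$,
\begin{equation}\label{eq:theta}
    \theta=V(\lfloor m/2^j\rfloor)
    \quad\text{at $j$ steps before and at $j$ steps after the middle.}
\end{equation}
In particular, $\theta=0$ at the end of the word. So the sequence
\[
    \cdots\mathsf c_0\mathsf c_0\;W_0\,W_1\cdots W_{2^{\ell-1}}\;\mathsf e_0\mathsf e_0\cdots,
\]
with $\theta=0$ outside the words, defines an orbit of $f$. Let $(x_0,\dots,x_n)$ be its segment from the middle of $W_0$ to the middle of $W_{2^{\ell-1}}$. By \eqref{eq:coding} and \eqref{eq:theta},
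\begin{equation}\label{eq:gap}
    |x_n-x_0|\le3^{1-\ell}.
\end{equation}

\subsection{Distortion of ratios}

The next lemma is a finite-time version, for secants, of the graph transform and distortion estimates in \cite[Section~3]{Dini}. For a $C^1$ map $g$ on the boxes, let $\psi=g-f$. Put $\varepsilon=\sup\|D\psi\|$, and let $\Omega$ be the modulus of continuity of $D\psi$, computed within each box. It is subadditive because the boxes are convex.

\begin{lemma}\label{lem:distortion}
Assume that $\varepsilon\le1/24$. Let $(z_j)$, $(z_j')$, $(z_j'')$, with $|j|\le J$, be three pieces of $g$-orbits. Suppose that for $-J\le j<J$ their $j$-th points lie in a common box, of type $\mathsf c$ if $j<0$ and of type $\mathsf e$ if $j\ge0$. Let $\tau_j'$ and $\tau_j''$ be the $\theta$-components of
\[
    \Delta_j'=z_j'-z_j,\qquad\Delta_j''=z_j''-z_j .
\]
Suppose that at $j=\pm J$ both vectors have norm at most $\rho$, and that in both the $\theta$-component is strictly the largest in modulus. Then
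\[
    \Bigl|\log\frac{\tau_J'}{\tau_{-J}'}-\log\frac{\tau_J''}{\tau_{-J}''}\Bigr|
    \le40\,\varepsilon+32\sum_{i=0}^J\Omega(2^{-i}\rho).
\]
\end{lemma}

\begin{proof}
Put $\mu_j=1/3$ for $j<0$ and $\mu_j=3$ for $j\ge0$. Then
\[
    \Delta_{j+1}'=\bigl(\operatorname{diag}(20,1/20,\mu_j)+P_j'\bigr)\Delta_j',
    \qquad
    P_j'=\int_0^1D\psi(z_j+t\Delta_j')\,dt,
\]
with $\|P_j'\|\le\varepsilon$. The same holds with double primes. None of the vectors vanishes, since the matrices are invertible.

If the $u$-component of $\Delta_j'$ realizes its norm, then the same is true at time $j+1$. If the $v$-component realizes the norm at time $j+1$, then it does so at time $j$, since otherwise
\[
    |\Delta_{j+1}'|\ge(\tfrac13-\varepsilon)|\Delta_j'|>(\tfrac1{20}+\varepsilon)|\Delta_j'| .
\]
By the hypothesis at $j=\pm J$, the $\theta$-component is therefore the largest at all times. Write
\[
    \Delta_j'=\tau_j'X_j',\qquad X_j'=(\xi_j',\zeta_j',1),\qquad|X_j'|=1,
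\]
and likewise with double primes. The multipliers $\lambda_j'=\tau_{j+1}'/\tau_j'$ and $\lambda_j''=\tau_{j+1}''/\tau_j''$ are within $\varepsilon$ of $\mu_j$. Hence $|\Delta_j'|,|\Delta_j''|\le2^{|j|-J}\rho$, and
\[
    \|P_j'-P_j''\|\le\Omega(|\Delta_j'-\Delta_j''|)\le2\,\Omega(2^{|j|-J}\rho)=:E_j .
\]

Put $a_j=|\xi_j'-\xi_j''|$, $b_j=|\zeta_j'-\zeta_j''|$ and $\eta_j=|P_j'X_j'-P_j''X_j''|$. Then
\begin{equation}\label{eq:eta}
    |\lambda_j'-\lambda_j''|\le\eta_j\le E_j+\varepsilon(a_j+b_j).
\end{equation}
Subtract the equations for the two $u$-components, and then those for the two $v$-components. Since the multipliers lie in $[1/4,4]$, we obtain
\[
    20\,a_j\le4a_{j+1}+2\eta_j,
    \qquad
    \tfrac14\,b_{j+1}\le\tfrac1{20}\,b_j+2\eta_j .
\]
Summing over $j$ and using $a_J,b_{-J}\le2$ gives $\sum(a_j+b_j)\le5+12\sum\eta_j$. Inserting this in \eqref{eq:eta} and using $12\varepsilon\le1/2$, we find
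\[
    \sum\eta_j\le10\varepsilon+2\sum E_j\le10\varepsilon+8\sum_{i=0}^J\Omega(2^{-i}\rho).
\]
Finally, $|\log\lambda_j'-\log\lambda_j''|\le4\eta_j$, and the lemma follows by summation.
\end{proof}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Given a small $r$, choose the least $\ell$ for which \eqref{eq:gap} ensures $\dist(x_0,x_n)\le r$. Then $\ell\le\log(1/r)$. We may assume that $\|g-f\|_{C^1}$ is small, since otherwise \eqref{eq:lower} holds.

Distances in the chart and in $M$ are comparable. Since $f$ and the chart are smooth,
\[
    \varepsilon\le C\|g-f\|_{C^1},
    \qquad
    \Omega(t)\le C\bigl(\omega_{D(g-f)}(t)+t\,\|g-f\|_{C^1}\bigr).
\]
By subadditivity, it is therefore enough to work in the chart and to bound $\varepsilon+\sum_{i\le\ell}\Omega(2^{-i}\delta)$ from below. Let $c_1=10^{-5}$, assume that $\delta\le c_1$, and let $q\ge0$ be the largest integer with $\delta\le c_13^{-q}$.

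Suppose that $g$ $\delta$-closes the segment, with $a,b,p$ as in Definition~\ref{def:closes}. The points $x_a$ and $x_b$ are within $c_1$ of $x_0$. By \eqref{eq:coding}, their previous symbol is $\mathsf c_0$ and their current symbol is $\mathsf e_0$. So they are the middles of two words $W_{m_a}$ and $W_{m_b}$, with $m_a<m_b$. Their $\theta$-coordinates $V(m_a)$ and $V(m_b)$ are at most $\delta$, so $2^{q+3}$ divides both integers, by \eqref{eq:V}. Write
\[
    m_b-m_a=2^{k+2}o,\qquad o\text{ odd},\qquad q<k<\ell,
\]
and put $J=k-q$ and $m=\lfloor m_a/2^k\rfloor$.

We select three pieces of the periodic orbit of $p$, indexed by $|j|\le J$:
\begin{itemize}
\item $(z_j)$ shadows the segment around the middle of $W_{m_a+2^k}$;
\item $(z_j'')$ shadows the segment around the middle of $W_{m_a+2^{k+1}}$;
\item $z_j'=g^jp$, which shadows $x_{a+j}$ for $j\ge0$ and $x_{b+j}$ for $j<0$.
\end{itemize}
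The four integers involved are congruent modulo $2^k$. So the three pieces visit the same boxes, as Lemma~\ref{lem:distortion} requires.

At the times $j=\pm J$, the shadowed points have $q$ further symbols in common. By \eqref{eq:coding}, their $u$- and $v$-components differ by at most $0.14\cdot3^{-q}$. By \eqref{eq:theta}, the following equalities hold up to errors of at most $2c_1$:
\begin{align*}
    3^q\tau_J'&=V(m)-V(m+1),\\
    3^q\tau_{-J}'&=V(m+4o)-V(m+1),\\
    3^q\tau_{\pm J}''&=V(m+2)-V(m+1).
\end{align*}
By \eqref{eq:V}, the three right-hand sides have modulus in $[1/3,1]$. So Lemma~\ref{lem:distortion} applies with $\rho=2\cdot3^{-q}\le6\delta/c_1$.

The first two right-hand sides have the same sign, and they differ by at least $1/27$. The logarithm of their ratio therefore has modulus at least $1/27$. The third one is the same at both ends. Taking the errors into account, we obtain
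\[
    \frac1{30}\le
    \Bigl|\log\frac{\tau_J'}{\tau_{-J}'}-\log\frac{\tau_J''}{\tau_{-J}''}\Bigr|
    \le40\,\varepsilon+32\sum_{i=0}^{\ell}\Omega(2^{-i}\cdot6\delta/c_1).
\]
Subadditivity of $\Omega$ now gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main}, converse part]
If $\omega$ is not slow, there are $\delta_k\to0$ such that $\omega(\delta_k)\log(1/\delta_k)$ is bounded. Take $f$ from Theorem~\ref{thm:example}, and put $r_k=\delta_k^3$. Any $g$ that $r_k^{1/3}$-closes the segment associated with $r_k$ satisfies
\[
    c\le\|g-f\|_\omega\,\Bigl(1+\bigl(1+3\log(1/\delta_k)\bigr)\,\omega(\delta_k)\Bigr).
\]
So $\|g-f\|_\omega$ is bounded away from zero as $k\to\infty$.
\end{proof}

The two other consequences stated after Theorem~\ref{thm:example} follow in the same way. Since $\omega_{D(g-f)}\le2\|g-f\|_{C^1}$, inequality \eqref{eq:lower} gives $\|g-f\|_{C^1}\ge c/(3+2\log(1/r))$. If $\omega$ is Dini, it gives
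\[
    \|g-f\|_\omega\ge c\Big/\Bigl(1+\sum_{i\ge0}\omega(2^{-i})\Bigr),
\]
uniformly in $r$ and in $\delta\le c$.

\begin{remark}
The periodic repetition of $W_0$ defines a periodic orbit of $f$ that passes close to $x_0$, although it follows no returning subsegment. For this reason the example does not decide whether Corollary~\ref{cor:closing} holds for moduli that are not slow.
\end{remark}

\begin{thebibliography}{99}
\footnotesize

\bibitem{ABC} F.~Abdenur, C.~Bonatti and S.~Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} 183 (2011), 1--60.

\bibitem{AZ} D.~V. Anosov and E.~V. Zhuzhoma, Closing lemmas, \emph{Differ. Equ.} 48 (2012), 1653--1699.

\bibitem{Arnaud} M.-C. Arnaud, Le ``closing lemma'' en topologie $C^1$, \emph{M\'em. Soc. Math. Fr.} 74 (1998).

\bibitem{AI} M.~Asaoka and K.~Irie, A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces, \emph{Geom. Funct. Anal.} 26 (2016), 1245--1254.

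\bibitem{BCW} C.~Bonatti, S.~Crovisier and A.~Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer, \emph{Publ. Math. IH\'ES} 109 (2009), 185--244.

\bibitem{CPZ} D.~Cristofaro-Gardiner, R.~Prasad and B.~Zhang, Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms, arXiv:2110.02925.

\bibitem{Crovisier} S.~Crovisier, Perturbation de la dynamique de diff\'eomorphismes en topologie $C^1$, \emph{Ast\'erisque} 354 (2013).

\bibitem{CP} S.~Crovisier and E.~Pujals, Strongly dissipative surface diffeomorphisms, \emph{Comment. Math. Helv.} 93 (2018), 377--400.

\bibitem{EH} O.~Edtmair and M.~Hutchings, PFH spectral invariants and $C^\infty$ closing lemmas, arXiv:2110.02463.

\bibitem{Forster} J.~Forster, A linear lower bound on the unbounded error probabilistic communication complexity, \emph{J. Comput. System Sci.} 65 (2002), 612--625.

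\bibitem{GS} S.~Gan and Y.~Shi, $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Adv. Math.} 407 (2022).

\bibitem{Gutierrez} C.~Gutierrez, A counter-example to a $C^2$ closing lemma, \emph{Ergodic Theory Dynam. Systems} 7 (1987), 509--530.

\bibitem{Herman} M.~Herman, Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies, \emph{C. R. Acad. Sci. Paris S\'er. I} 312 (1991), 989--994.

\bibitem{Hirsch} M.~W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{Katok} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem{Mai} J.~Mai, A simpler proof of $C^1$ closing lemma, \emph{Sci. Sinica Ser. A} 29 (1986), 1020--1031.

\bibitem{Mane} R.~Ma\~n\'e, An ergodic closing lemma, \emph{Ann. of Math.} 116 (1982), 503--540.

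\bibitem{Pugh1} C.~Pugh, The closing lemma, \emph{Amer. J. Math.} 89 (1967), 956--1009.

\bibitem{Pugh2} C.~Pugh, An improved closing lemma and a general density theorem, \emph{Amer. J. Math.} 89 (1967), 1010--1021.

\bibitem{PR} C.~Pugh and C.~Robinson, The $C^1$ closing lemma, including Hamiltonians, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 261--313.

\bibitem{Smale} S.~Smale, Mathematical problems for the next century, \emph{Math. Intelligencer} 20 (1998), no.~2, 7--15.

\bibitem{Dini} \emph{SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms}, arXiv:2607.13530 (2026).

\bibitem{Tyler} D.~E. Tyler, A distribution-free $M$-estimator of multivariate scatter, \emph{Ann. Statist.} 15 (1987), 234--251.

\end{thebibliography}

\end{document}
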